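\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{fullpage}

\newtheorem{theorem}{Theorem}
\newtheorem{claim}[theorem]{Claim}

\DeclareMathOperator\E{E}
\DeclareMathOperator\ind{ind}
\DeclareMathOperator\vol{vol}
\def\eps{\varepsilon}
\def\F{\mathbb{F}}
\def\one{\mathbf{1}}
\providecommand\abs[1]{\lvert#1\rvert}
\providecommand\norm[1]{\lVert#1\rVert}
\providecommand\ceil[1]{\lceil#1\rceil}
\providecommand\floor[1]{\lfloor#1\rfloor}
\providecommand\ip[1]{\langle#1\rangle}

\begin{document}
\title{How many rounds does it take to test bipartiteness?}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Bogdanov and Trevisan (CCC 2004) proved that a non-adaptive tester for bipartiteness of dense graphs needs $\Omega(1/\eps^2)$ queries. Bogdanov and Li (2010) showed, under a conjecture about random subgraphs, that an adaptive tester can do with polynomially fewer. We ask how much adaptivity such a saving takes, and prove that $r$ rounds of queries are worth a factor of $r^2$: for all $r\le\eps^{-c/\log\log(1/\eps)}$, the query complexity of $r$-round testers is $\tilde\Theta(1/\eps^2r^2)$. No conjecture is assumed.

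The lower bound extends to polynomially large $r$. Testing with $\eps^{-2+\eta}$ queries therefore takes $\tilde\Omega(\eps^{-\eta/2})$ rounds, and for small $\eta$ we show that $\eps^{-\eta/2-2^{-\Omega(1/\eta)}}$ rounds are enough. The upper bound rests on a method for sampling $t$-step random walks in $\tilde O(\sqrt t)$ rounds while looking at a sublinear part of the graph.
\end{abstract}

\section{Introduction}

In the dense graph model, an algorithm examines an $n$-vertex graph by asking whether pairs of vertices are adjacent. The graph is {\em $\eps$-far from bipartite} if every 2-coloring leaves more than $\eps\binom n2$ edges monochromatic. A {\em tester} must accept bipartite graphs and reject $\eps$-far graphs, each with probability at least $2/3$. It is {\em one-sided} if it never rejects a bipartite graph. It runs in {\em $r$ rounds} if it submits its queries in $r$ batches, choosing each batch after seeing the answers to the earlier ones. We write $Q(\eps,r)$ for the least number of queries with which an $r$-round tester can handle graphs of all sizes.

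Goldreich, Goldwasser and Ron~\cite{GGR} showed that polynomially many queries in $1/\eps$ suffice. Alon and Krivelevich~\cite{AK} reduced this to $\tilde O(1/\eps^2)$ queries in a single round, and Xu~\cite{Xu} recently removed the logarithmic factors. Bogdanov and Trevisan~\cite{BT} proved lower bounds of $\Omega(1/\eps^2)$ for one round and $\Omega(1/\eps^{3/2})$ for any number of rounds.

The gap between these two bounds made bipartiteness a test case for the power of adaptivity, which in this model can give at most a quadratic saving~\cite{GT}. Gonen and Ron~\cite{GonR} gave an adaptive tester with $\tilde O(1/\eps^{3/2})$ queries for graphs of degree $O(\eps n)$. Goldreich and Ron~\cite{GolR11} found other graph properties for which adaptivity gives a polynomial saving. Bogdanov and Li~\cite{BL} obtained such a saving for bipartiteness in all graphs, provided that a random subgraph on $\tilde O(1/\eps)$ vertices of an $\eps$-far graph is $\tilde\Omega(\eps)$-far.

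These works compare one round with unboundedly many. Canonne and Gur~\cite{CG} began a systematic study of what lies in between and proved hierarchy theorems in other testing models. For bipartiteness in the adjacency list model, Fei and Rubinfeld~\cite{FR} showed that at constant $\eps$ a nearly optimal tester needs only $O(\log n)$ rounds. One might expect logarithmically many rounds to give the full benefit of adaptivity in dense graphs as well. We show that they save only a polylogarithmic factor.

\subsection{Our result}

We determine the trade-off between rounds and queries in a wide range.

\begin{theorem}
\label{thm:main}
There is a constant $c>0$ such that for all $1\le r\le\eps^{-c/\log\log(1/\eps)}$,
\[ Q(\eps,r)=\tilde\Theta\Bigl(\frac1{\eps^2r^2}\Bigr). \]
The upper bound is attained by a one-sided tester.
\end{theorem}

Both halves hold in greater generality.

\begin{theorem}
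\label{thm:lower}
For all $1\le r\le\eps^{-1/3}$ we have $Q(\eps,r)=\Omega\bigl(1/(\eps r\log(1/\eps))^2\bigr)$.
\end{theorem}

\begin{theorem}
\label{thm:upper}
There is a constant $C$ with the following property. Let $h\ge0$ and $r\ge1$ be integers with $(r\log(1/\eps))^{C(h+1)}\le1/\eps$. Then bipartiteness has a one-sided tester that makes $O(\eps^{-2}r^{-2}\log^2(1/\eps))$ queries in $O(r^{1+2^{-h}}\log^{11}(1/\eps))$ rounds.
\end{theorem}

To obtain the upper bound in Theorem~\ref{thm:main}, take $h=\ceil{\log\log(1/\eps)}$, so that $r^{2^{-h}}\le2$, and divide $r$ by a polylogarithmic factor. If $r$ is too small for this, use the tester of~\cite{AK}.

The main tool for Theorem~\ref{thm:upper} is a general statement about random walks. To {\em list} a node of a multigraph is to obtain its whole adjacency list.

\begin{theorem}
\label{thm:walks}
Let $\Gamma$ be a multigraph on $M$ nodes with degrees between $1$ and $\Delta$. Let $h\ge0$, $t\ge1$ and $N$ be integers with $h\le\log M$, $t,\Delta\le M$ and $\sqrt M\le N\le M$. Given any $N$ starting nodes, possibly repeated, one can sample independent $t$-step random walks from them, up to total variation distance $O(1/M)$, using
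\[ O\bigl((h+1)\,t^{(1+2^{-h})/2}\log^2M\bigr)\ \text{rounds}
\quad\text{and}\quad
M\,(N/M)^{1/(h+1)}\,(t\Delta\log M)^{O(1)}\ \text{listings}. \]
\end{theorem}

\paragraph{On the range of $r$} Fix a small $\eta>0$. By Theorem~\ref{thm:lower}, a tester with $\eps^{-2+\eta}$ queries needs $\tilde\Omega(\eps^{-\eta/2})$ rounds. By Theorem~\ref{thm:upper} with $h=\Theta(1/\eta)$, there is one with $\eps^{-\eta/2-2^{-\Omega(1/\eta)}}$ rounds. We do not close this gap, and our upper bound does not reach the far end of the trade-off. There Theorem~\ref{thm:lower} says that any tester with $\tilde O(1/\eps^{3/2})$ queries must use $\tilde\Omega(\eps^{-1/4})$ rounds.

\paragraph{Comparison with earlier work} We know of no earlier lower bound beyond $\Omega(1/\eps^{3/2})$ even for two rounds. Theorem~\ref{thm:upper} includes the subquadratic query bound of Bogdanov and Li, and it needs no assumption. We avoid their conjecture rather than prove it.

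The idea of building long walks out of stored short ones is due to Das Sarma, Gollapudi and Panigrahy~\cite{DGP}, who used it to simulate $t$ steps in about $\sqrt t$ passes over a stream. Their method saves space but not queries: once it saves passes, the total length of the stored walks exceeds the number of nodes. The point of Theorem~\ref{thm:walks} is that most of the graph is never looked at.

\subsection{The tester of Bogdanov and Li}

Bogdanov and Li contract the high-degree part of a random subgraph and give what remains to the sparse tester of Goldreich and Ron~\cite{GolR99}. On a graph with $M$ nodes, that tester runs about $\sqrt M$ random walks from a common start and looks for two that end at the same node with different parities.

The walks are what costs rounds. If a $\delta$ fraction of the edges must be removed to make the graph bipartite, they may need $1/\delta^2$ steps, and each step waits for the previous one. We will see that $1/\eps^2r^2$ queries pay for enough contraction to reach $\delta\approx1/r$. Running the walks step by step would then take $r^2$ rounds, the square of what we want.

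Two sparse graphs with $\delta\approx1/L$ show where the loss comes from.
\begin{itemize}
\item $\Gamma_1$: a random cubic graph in which every edge is replaced by a path of odd length $L$.
\item $\Gamma_2$: an odd cycle of $L$ large layers, with a few random matchings between consecutive layers.
\end{itemize}
In $\Gamma_1$ a walk needs $L^2$ steps to cross a path, but breadth-first search crosses it in $L$ rounds and few queries. In $\Gamma_2$ breadth-first search soon reads whole layers. There, however, a walk spreads out quickly, so it can soon reach the start of a walk that was computed in advance from a random node. A general graph can mix these two behaviors at many scales.

\subsection{Our proof}

Sections~\ref{sec:cells} and~\ref{sec:game} reduce the dense problem to a sparse one, following the plan of~\cite{BL}. The difference is that we first identify every vertex with one of $O(1/\eps)$ sampled neighbors, and then sample edges rather than vertices. A union bound shows that distance is preserved, so no conjecture is needed. Section~\ref{sec:odd} shows that walks of length $\tilde O(r^2)$ find an odd cycle in the resulting graph.

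Section~\ref{sec:walks} proves Theorem~\ref{thm:walks}. We look for a stopping rule under which each walker either travels $s$ steps inside a small explored region, as in $\Gamma_1$, or stops at a well-spread location, as in $\Gamma_2$. Such a rule comes from a quadratic program with condition number $O(s)$, so accelerated gradient descent finds it in $\tilde O(\sqrt s)$ rounds. A walker that stops continues along a stored $s$-step walk. The stored walks are produced recursively in the same way. Section~\ref{sec:upper} puts the pieces together.

The lower bound, in Section~\ref{sec:lower}, uses a blowup of a graph like $\Gamma_1$. For this graph $\eps\approx1/LM$. We show that with fewer than $cM^2$ queries, the known pieces of a hidden path can only grow to length $O(r\log M)$ in $r$ rounds. For $L\approx r\log M$ this is too short to reveal a useful cycle, and $M^2\approx1/\eps^2L^2$.

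\subsection{Notation}

We assume throughout that $\eps$ is sufficiently small. Logarithms written $\log$ are in base 2. In Sections~\ref{sec:cells} and~\ref{sec:game}, an edge of the input graph $G$ is an ordered pair of adjacent vertices. The {\em density} of a set of vertices or pairs is the fraction of all vertices or pairs that it contains, and $\deg(u)$ is the density of the neighborhood of $u$. If $G$ is $\eps$-far from bipartite, then under every 2-coloring the monochromatic edges have density at least $\eps/2$.

A {\em Poisson sample of intensity $\tau$} from a set of vertices or pairs is a uniform Poisson process on that set whose expected size is $\tau$ times its density. We use the following standard form of the Chernoff bound. If $Y$ is a sum of values in $[0,7]$ over the points of a Poisson process, then with probability at least $1-k^{-10}$,
\begin{equation}
\label{eq:tail}
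Y\le2\E Y+O(\log k)\qquad\text{and}\qquad\E Y\le2Y+O(\log k).
\end{equation}

As in~\cite{BL}, an {\em XOR game} is a multigraph whose edges have signs in $\F_2$. We call its vertices {\em nodes}, and its edges {\em even} or {\em odd} according to their sign. A coloring $\chi$ {\em violates} an edge $xy$ if $\chi(x)+\chi(y)$ differs from the sign. The game is {\em satisfiable} if some coloring violates no edge. The {\em parity} of a walk is the sum of its signs.

The degree $d(x)$ of a node is the length of its adjacency list, in which a loop appears once, and $\vol(\Gamma)=\sum_xd(x)$. A random walk follows a uniformly random entry of the current list.

\section{Splitting the vertices into cells}
\label{sec:cells}

Let $k=\ceil{1000/\eps}$ and $\Lambda=\ceil{200\ln k}$, and assume $r\le k^{1/3}$. Choose independent random vertices $s_1,\dots,s_k$ of $G$. Let $\ind(u)$ be the least $i$ such that $u$ is adjacent to $s_i$, or $k+1$ if there is none. For $i\le k$, the {\em cell} $C_i$ consists of the vertices of index $i$. If $G$ is bipartite, every cell lies on one side.

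Querying the $s_i$ in blocks of doubling length finds $\ind(u)$ with at most $2\min(\ind(u),k)$ queries in $O(\log k)$ rounds. The next procedure samples the edges leaving a cell. It uses the fact that vertices of index $i$ rarely have degree much above $1/i$.

\begin{quote}
{\bf Algorithm Scan}$(i,\tau)$: Take a Poisson sample of vertices of intensity $\tau\Lambda/i$. For each sampled $u$, query $(u,s_i)$, and if this is an edge compute $\ind(u)$. If $\ind(u)=i$, query $(u,v)$ for $i$ random vertices $v$ and choose a random $j\in\{1,\dots,\Lambda\}$. If at least $j$ of these queries found edges, output the $j$th such edge $(u,v)$ together with $\ind(v)$.
\end{quote}

Scan takes $O(\log k)$ rounds and at most $6k$ queries per sampled vertex. Let $\kappa_i\tau$ be its expected number of queries, given $s_1,\dots,s_k$.

\begin{claim}
\label{claim:cells}
With probability at least $0.96$ over $s_1,\dots,s_k$, the following hold.
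\begin{enumerate}
\item For $j=k$ and for $j=\ceil{k/r}$, the edges $(u,v)$ with $\ind(u)>j$ have density at most $100/j$.
\item $\sum_i\kappa_i=O(\log^2k)$.
\item For all $i$ and $\tau$, the output of {\rm Scan}$(i,\tau)$ is a Poisson sample of intensity $\tau$ from the edges $(u,v)$ with $u\in C_i$, with at most $\tau k^{-19}$ points missing in expectation.
\end{enumerate}
\end{claim}

\begin{proof}
We apply Markov's inequality four times. The expected density in (1) is $\E_u[\deg(u)(1-\deg(u))^j]\le1/j$.

For (2), note that $\deg(u)\E[\ind(u)]\le1$ for every $u$. Write $u\sim v$ for adjacency. Then
\[ \kappa_i\le\frac\Lambda i\Bigl(1+2\E_u[\one_{u\sim s_i}\min(\ind(u),i)]\Bigr)+\Lambda\Pr_u[u\in C_i]+2\E_{u,v}[\one_{u\in C_i}\one_{u\sim v}\ind(v)]. \]
Since $\min(\ind(u),i)$ does not depend on $s_i$, the first term has expectation at most $3\Lambda/i$. The second terms sum to at most $\Lambda$, and the third terms sum to at most $2$ in expectation.

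For (3), each $u$ satisfies $(\ind(u)-1)\deg(u)\le20\ln k$ with probability at least $1-k^{-20}$. So we may assume that this holds outside a set of density $100k^{-20}$. For $u\in C_i$ let $X$ be the number of edges found by the $i$ queries, so $\E X=i\deg(u)$. The output is a Poisson process in which $u$ has intensity $(\tau/i)\E[\min(X,\Lambda)]$ and is paired with a uniformly random neighbor. In an exact sample this intensity would be $(\tau/i)\E X$. The difference is at most $\tau\Pr[X>\Lambda]$. Outside the exceptional set $\E X\le21\ln k$, and so $\Pr[X>\Lambda]\le k^{-20}$.
\end{proof}

Our tester scans each cell with total intensity at most $3k^2$, so with probability $1-k^{-15}$ no point is ever missing. In the soundness analysis we therefore treat scans as exact, as if the missing points were supplied for free.

\section{From a dense graph to a sparse XOR game}
\label{sec:game}

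Let $\tau=k^2/r^2$ and $j=\ceil{k/r}$. We first contract the part of $G$ that has high degree.

\begin{quote}
{\bf Algorithm Merge}: Run Scan$(i,\tau)$ for all $i\le j$. Form a multigraph on $\{1,\dots,k\}$ by joining $\ind(u)$ to $\ind(v)$ for every output $(u,v)$ with $\ind(v)\le j$. If it is not bipartite, reject. Otherwise call its components {\em groups} and fix a proper coloring $\phi\colon\{1,\dots,k\}\to\F_2$.
\end{quote}

We view an edge of $G$ from $C_i$ to $C_{i'}$ as an edge of sign $1+\phi(i)+\phi(i')$ between the groups of $i$ and $i'$. We call it {\em useful} unless it becomes an even loop. A coloring $\chi$ of the groups gives the color $\chi(x)+\phi(i)$ to all vertices of $C_i$, where $x$ is the group of $i$. An edge between cells is then monochromatic exactly when $\chi$ violates it.

The proof of the next claim is the sampling argument of Karger, Klein and Tarjan~\cite{KKT}.

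\begin{claim}
\label{claim:merge}
With probability at least $0.99$, either Merge rejects or the useful edges have density $O(r/k)$.
\end{claim}

\begin{proof}
By Claim~\ref{claim:cells}, edges with an endpoint of index above $j$ have density $O(r/k)$. Now let the intensity of the sample grow from $0$ to $\tau$. At intensity $\tau'$, let $\rho(\tau')$ be the density of useful edges among the first $j$ cells, or $0$ if the sample already contains an odd cycle. This function does not increase. Useful edges arrive at rate $\rho(\tau')$, and each one merges two groups or closes the first odd cycle. This can happen at most $j$ times. Hence $\tau\E\rho(\tau)\le j$, that is, $\E\rho(\tau)\le2r/k$. Markov's inequality finishes the proof.
\end{proof}

Some groups may have many useful edges or be expensive to scan. We measure this and split such groups.

\begin{quote}
{\bf Algorithm Split}: Run Scan$(i,\tau)$ for all $i\le k$. For each group $x$, let $Y_x$ be the number of useful edges output by its cells, plus $1/k$ times the number of queries spent on its cells. Give $x$ a set of $m_x=1+\floor{Y_x}$ {\em copies}.
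\end{quote}

\paragraph{Specification of $\Gamma$} Let $\omega(x,y,s)$ be the density of useful edges from group $x$ to group $y$ with sign $s$. It is symmetric in $x$ and $y$. Let $M=\ceil{Ck\log^2k}$ and $\Delta_0=\ceil{Cr^2\log k}$ for a large constant $C$. The nodes of the game $\Gamma$ are the copies, padded with extra nodes to a total of $M$. There are three kinds of edges.
\begin{enumerate}
\item {\em Sampled edges.} For each unordered pair of copies $a$ of $x$ and $b$ of $y$, allowing $a=b$, and for each sign $s$, the number of edges $ab$ of sign $s$ is an independent Poisson variable with mean $k^2\omega(x,y,s)/m_xm_y$.
\item {\em Expander edges.} If $m_x\ge2$, fix a graph of bounded degree on the copies of $x$ in which every set $S$ of at most $m_x/2$ copies has at least $\abs S$ outgoing edges. Such graphs exist in every size, see~\cite{PY}. Each of its edges gives $\Delta_0$ parallel even edges.
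\item {\em Loops.} A node that has degree $d$ so far receives $d+1$ even loops.
\end{enumerate}

\paragraph{Implementation of $\Gamma$} We generate the sampled edges only when needed. To list a copy $a$ of $x$ for the first time, scan all cells of $x$ with intensity $k^2/m_x$. Each useful edge that leads to a group $y$ is attached to a uniformly random copy $b$ of $y$. If $b$ was listed before, we discard the edge, since the edges between $a$ and $b$ are already determined by the list of $b$. Nodes requested in the same round are scanned in parallel and processed in a fixed order.

Every edge count is thus drawn once, independently and with the specified mean. So the answers are distributed as if $\Gamma$ had been drawn in advance.

\begin{claim}
\label{claim:game}
Assume the conclusions of Claims~\ref{claim:cells} and~\ref{claim:merge}, and that Merge did not reject. With probability $1-O(1/k)$ the following hold.
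\begin{enumerate}
\item There are at most $M$ copies, all degrees are $O(r^2\log k)$, and $\vol(\Gamma)=O(rk\log^3k)$.
\item Every listing takes $O(kr^2\log k)$ queries.
\item If $G$ is $\eps$-far from bipartite, every coloring of $\Gamma$ violates at least $k$ edges.
\end{enumerate}
\end{claim}

\begin{proof}
Let $\omega_x$ be the density of useful edges leaving $x$, and let $\kappa_x$ be the sum of $\kappa_i$ over the cells of $x$. Then $\E Y_x=\tau(\omega_x+\kappa_x/k)$. Each sampled vertex contributes at most $7$ to $Y_x$, so (\ref{eq:tail}) gives
\[ \sum_xY_x=O\Bigl(\frac{k\log^2k}r\Bigr)\qquad\text{and}\qquad\frac{k^2}{m_x}\Bigl(\omega_x+\frac{\kappa_x}k\Bigr)=\frac{r^2\E Y_x}{m_x}=O(r^2\log k)\ \text{ for all }x. \]
The first bound shows that there are at most $M$ copies. The second, with (\ref{eq:tail}) again, shows that every copy has at most $\Delta_0$ sampled edges and that (2) holds. There are $O(rk)$ sampled edges in all. Since $m_x\le2Y_x$ whenever $m_x\ge2$, there are $O(\Delta_0\sum_xY_x)=O(rk\log^3k)$ expander edges. This proves (1).

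For (3), fix a coloring of the groups. It violates useful edges of density at least $\eps/2-200/k\ge\eps/4$. The number of sampled edges that it violates is therefore Poisson with mean at least $k^2\eps/8\ge125k$, and it is below $k$ with probability at most $4^{-k}$. We take a union bound over the at most $2^k$ colorings of the groups.

Now take any coloring of the copies and give all copies of each group their majority color. If this recolors $p$ copies, it repairs at least $p\Delta_0$ expander edges and breaks at most $p\Delta_0$ sampled edges. So the original coloring also violated at least $k$ edges.
\end{proof}

\section{Finding odd cycles by random walks}
\label{sec:odd}

The following is a version of the theorem of Goldreich and Ron~\cite{GolR99}. Like Fei and Rubinfeld~\cite{FR}, we prove it using the hyperplane rounding of Goemans and Williamson~\cite{GW}. We include the proof because we need signs and the dependence on $\delta$.

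\begin{claim}
\label{claim:odd}
Let $\Gamma$ be an XOR game on $M$ nodes with degrees between $1$ and $\Delta$, in which even loops make up at least half of every list. Suppose every coloring violates at least $\delta\vol(\Gamma)$ edges, and let $t=\ceil{100\delta^{-2}\ln(2M)}$. For a suitable constant $C$, choose $\ceil{C\Delta/\delta}$ uniformly random nodes and run $\ceil{C\sqrt M}$ independent $t$-step walks from each. With probability at least $0.9$, their edges contain a closed walk of odd parity.
\end{claim}

\begin{proof}
Let $p_v^s$ be the distribution of the pair (endpoint, parity) of an $s$-step walk from $v$. For a list entry $e$ that leads from $v$ to $w$ with sign $a$, let $p_e^s$ be $p_w^s$ with the parity shifted by $a$. Then $p_v^{s+1}$ is the average of $p_e^s$ over the entries at $v$.

Choose $e$ uniformly among all list entries. Both $v$ and $w$ then have the stationary distribution $\pi(x)=d(x)/\vol(\Gamma)$. Let $H_s$ be the expected entropy of $p_v^s$, in nats. Since relative entropy dominates squared Hellinger distance,
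\[ H_{s+1}-H_s=\E\,\mathrm{KL}(p_e^s\,\Vert\,p_v^{s+1})\ge\E\bigl\lVert\sqrt{p_e^s}-\sqrt{p_v^{s+1}}\bigr\rVert_2^2. \]
We have $0\le H_s\le\ln(2M)$, so for some $s<t$ the left side is at most $\delta^2/100$. Fix this $s$ and write $p_v=p_v^s$ and $p_e=p_e^s$. At least half of the entries at $v$ have $p_e=p_v$. By the triangle inequality, $\E\norm{\sqrt{p_e}-\sqrt{p_v}}_2^2\le6\delta^2/100$.

Define vectors $\psi_v(y)=\sqrt{p_v(y,0)}-\sqrt{p_v(y,1)}$. Then $\E\norm{\psi_v-(-1)^a\psi_w}_2^2\le12\delta^2/100$. Call $v$ {\em mixing} if $\sum_y\sqrt{p_v(y,0)p_v(y,1)}\ge1/4$. If $v$ is not mixing, then $\norm{\psi_v}_2^2\ge1/2$.

Color each node by the side of a random hyperplane on which $\psi_v$ lies. An entry between two nodes that are not mixing is violated with probability at most half the distance between the normalizations of $\psi_v$ and $(-1)^a\psi_w$. This is at most $\sqrt2\,\norm{\psi_v-(-1)^a\psi_w}_2$. Hence
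\[ \delta\le2\pi(\text{mixing nodes})+\sqrt{24/100}\,\delta, \]
and the mixing nodes have stationary measure at least $\delta/4$. They form at least a $\delta/4\Delta$ fraction of all nodes, so we choose one with probability at least $0.99$.

Let $v$ be mixing and put $c_y=\min(p_v(y,0),p_v(y,1))$. By the Cauchy--Schwarz inequality, $\sum_yc_y\ge1/16$. Run a Poisson number of $s$-step walks from $v$, with mean $n_0=C\sqrt M/2$. The events that $y$ is reached with both parities are independent, and they have probabilities at least $(1-e^{-n_0c_y})^2$. If $n_0c_y\ge5$ for some $y$, that event has probability above $0.98$. Otherwise the probabilities sum to at least $\sum_y(n_0c_y)^2/36\ge n_0^2/(36\cdot256M)$, which exceeds $5$ for large $C$. Finally, with probability $0.99$ the Poisson number is at most $C\sqrt M$.
\end{proof}

\section{Running random walks in few rounds}
\label{sec:walks}

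In this section we prove Theorem~\ref{thm:walks}. Let $P$ be the transition matrix of $\Gamma$. We treat measures on the nodes as row vectors. To compute $zP$ it is enough to have listed the support of $z$.

\paragraph{Spreading the walkers} Our stopping rule is a variant of the filling scheme (see~\cite{LW}), in which every node absorbs a bounded amount of mass and passes on the rest. The program that defines it is the $\ell_1$-regularized PageRank problem of Fountoulakis et al.~\cite{FRS}. Fountoulakis and Yang~\cite{FY} asked how local accelerated methods are on this problem. We can afford polynomial losses in $\alpha$ and $\Delta$ below, but the cost must be linear in $N/\sigma$. We achieve this by lowering the capacity of the nodes by only a factor of two at a time.

\begin{claim}
\label{claim:fill}
Let $0<\alpha\le1/2$ and $0<\sigma\le N$. Let $\mu$ be a known measure of total mass at most $N$ with $\mu\le2\sigma$ at every node. We can compute a vector $z\ge0$ that satisfies
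\begin{equation}
\label{eq:super}
\mu+(1-\alpha)zP\le z+\sigma\quad\text{at every node,}
\end{equation}
and list its support, in $O(\alpha^{-1/2}\log(\Delta N/\alpha\sigma))$ rounds of $O(\Delta N/\alpha\sigma)$ listings each.
\end{claim}

\begin{proof}
Use the inner product $\ip{a,b}=\sum_xa(x)b(x)/d(x)$ and its norm. The operator $Lz=z-(1-\alpha)zP$ is self-adjoint with spectrum in $[\alpha,2]$. We minimize
\[ F(z)=\tfrac12\ip{z,Lz}-\ip{\mu,z}+\tfrac\sigma2\ip{\one,z}\qquad\text{over }z\ge0. \]
The gradient is $Lz-\mu+\sigma/2$, and it is nonnegative at the minimizer $z^*$. Let $\theta=\sqrt{\alpha/2}$ and $z_{-1}=z_0=0$, and iterate
\[ y_j=z_j+\frac{1-\theta}{1+\theta}(z_j-z_{j-1}),\qquad z_{j+1}=\max\Bigl(0,\ y_j-\tfrac12\bigl(Ly_j-\mu+\tfrac\sigma2\bigr)\Bigr). \]
This is Nesterov's accelerated projected gradient method. For an $\alpha$-strongly convex function with $2$-Lipschitz gradient on a closed convex set, it satisfies~\cite[Theorem 10.42]{Beck}
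\[ F(z_j)-F(z^*)\le(1-\theta)^j\Bigl(F(z_0)-F(z^*)+\tfrac\alpha2\norm{z_0-z^*}^2\Bigr). \]
Strong convexity gives $\frac\alpha2\norm{z-z^*}^2\le F(z)-F(z^*)$ for all $z\ge0$. As $F(0)=0$, the right side above is at most $2(1-\theta)^j\abs{F(z^*)}$.

Put $A=\sigma N/\alpha$. Since $\norm\mu^2\le2\sigma N$, every $z\ge0$ satisfies $F(z)\ge\frac\sigma2\ip{\one,z}-A$. Therefore $\abs{F(z^*)}\le A$, and so $F(z_j)\le A$ for all $j$. It follows that $\norm{z_j}_1\le\Delta\ip{\one,z_j}\le4\Delta N/\alpha$ and $\norm{y_j}_1\le12\Delta N/\alpha$.

A node lies in the support of $z_{j+1}$ only if the vector $\frac12(y_j+(1-\alpha)y_jP+\mu)$ exceeds $\sigma/4$ there. This vector has $\ell_1$-norm at most $\norm{y_j}_1+N/2$. So the support has size at most $50\Delta N/\alpha\sigma$, and we list it in one round before the next iteration.

Finally, $\norm{z_j-z^*}^2\le(4A/\alpha)(1-\theta)^j$. After the stated number of iterations this is at most $\sigma^2/16\Delta$. Every coordinate of $L(z_j-z^*)$ is then at most $2\sqrt\Delta\,\norm{z_j-z^*}\le\sigma/2$ in absolute value. Hence $Lz_j\ge\mu-\sigma$, which is (\ref{eq:super}).
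\end{proof}

\begin{claim}
\label{claim:stop}
Let $N,s\ge1$ and $0<\sigma\le1/2$, and suppose at most $N$ walkers sit at known nodes. In $O(\sqrt s\log^2(\Delta sN/\sigma))$ rounds of $O(\Delta sN/\sigma)$ listings each, we can compute a randomized stopping rule with two properties.
\begin{enumerate}
\item Until it stops, a walker only takes steps from listed nodes.
\item If $\nu_a(y)$ is the probability that walker $a$ stops at $y$ after fewer than $s$ steps, then $\sum_a\nu_a(y)\le2\sigma$ for every node $y$.
\end{enumerate}
\end{claim}

\begin{proof}
Let $\alpha=1/2s$, $J=\ceil{\log(N/\sigma)}$ and $\sigma_j=N/2^j$. The rule has $J$ phases, and a walker stops when it completes the last one. Let $\mu_0(x)$ be the number of walkers at $x$. If walker $a$ completes phase $j$ at node $X_a$ after $T_a$ steps in all, define
\[ \mu_j(x)=\sum_a\E\bigl[(1-\alpha)^{T_a}\one_{X_a=x}\bigr]. \]
This measure has total mass at most $N$. We arrange by induction that $\mu_j\le\sigma_j$.

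Apply Claim~\ref{claim:fill} to $\mu_{j-1}$ and $\sigma_j$ to obtain $z$. During phase $j$, a walker at $x$ takes a step with probability $z(x)/(z(x)+\sigma_j)$ and otherwise completes the phase. This gives (1), and it lets us compute $\mu_j$ without further listings.

Let $g(x)$ be the expected number of visits to $x$ during the phase, summed over the walkers, where a visit at time $T$ has weight $(1-\alpha)^T$. Then $g$ is the limit of the iteration
\[ g\ \longmapsto\ \mu_{j-1}+(1-\alpha)\Bigl(\frac{gz}{z+\sigma_j}\Bigr)P \]
started at $0$. By (\ref{eq:super}), this map preserves the inequality $g\le z+\sigma_j$. So $\mu_j=g\sigma_j/(z+\sigma_j)\le\sigma_j$, as required. Since $(1-\alpha)^s\ge1/2$, we get $\sum_a\nu_a\le2\mu_J\le2\sigma$.
\end{proof}

\paragraph{Continuing along stored walks} Let $\Lambda'=\ceil{6\ln M}$. A {\em pool} is a Poisson process of unit intensity on $\{\text{nodes}\}\times[0,2\sigma\Lambda']$, in which each point above a node $y$ carries an independent $s$-step random walk from $y$. The next procedure uses a fresh pool to advance every walker by at least $s$ steps. The way it hands out the stored walks resembles the soft local times of Popov and Teixeira~\cite{PT}.

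\begin{quote}
{\bf Algorithm Advance}: Compute the rule of Claim~\ref{claim:stop}. Above each node $y$, give the walkers disjoint intervals, the one for $a$ having length $\Lambda'\nu_a(y)$. Also give $a$ a private interval of length $\Lambda'(1-\sum_y\nu_a(y))$ with its own Poisson process of unit intensity. Walker $a$ picks a uniformly random point among those in its intervals.

If the point lies above $y$, sample the path of $a$ conditioned on stopping at $y$ after fewer than $s$ steps, and append the walk carried by the point. If the point is private, sample the first $s$ steps of $a$ conditioned on not stopping earlier.
\end{quote}

The intervals fit by property (2), and by property (1) the conditioned paths need no further listings.

The intervals of a walker have total length $\Lambda'$, so they contain a point except with probability $M^{-6}$. Given that they do, the chosen point lies above $y$ with probability exactly $\nu_a(y)$. The new segment of $a$ is therefore a random walk run until a stopping time that is at least $s$. Different walkers use disjoint parts of the pool, so their segments are independent given the past.

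Now call Advance $K$ times with independent pools. Except with probability $KNM^{-6}$, the result can be obtained by drawing independent infinite walks and cutting them into segments by the successive rules. In particular the first $Ks$ steps of the walkers are independent random walks.

\begin{proof}[Proof of Theorem~\ref{thm:walks}]
Let $R=\ceil{t^{(1+2^{-h})/2}}$ and $q=(N/M)^{1/(h+1)}$. Define
\[ t_0=R,\qquad K_i=\ceil{R/\sqrt{t_i}},\qquad t_{i+1}=K_it_i,\qquad N_i=Mq^{i+1}. \]
By induction $R^{2-2^{-i}}\le t_i\le2R^2$, and so $K_i\sqrt{t_i}\le3R$. Since $(1+x)(2-x)\ge2$ for $0\le x\le1$, we have $t_h\ge t$. Also $N_h=N$.

Level $i$ of the algorithm produces $t_i$-step walks for at most $N_i$ walkers. Level $0$ does so step by step, using $R$ rounds and $RMq$ listings.

Level $i+1$ sets $s=t_i$ and $\sigma=N_i/(4K_i\Lambda'M)$, and draws the points of $K_i$ independent pools. Their total number is Poisson with mean $N_i/2$, so it exceeds $N_i$ with probability $e^{-\Omega(\sqrt M)}$. One call to level $i$ supplies walks for all of these points. We then call Advance $K_i$ times.

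By Claim~\ref{claim:stop}, these $K_i$ calls take $O(K_i\sqrt{t_i}\log^2M)=O(R\log^2M)$ rounds. The number of listings in each round is
\[ O(\Delta t_iN_{i+1}/\sigma)=O(\Delta t_iK_i\Lambda'\cdot Mq). \]
Summing over the levels gives the stated bounds. The failure probabilities of all levels add up to $O(1/M)$.
\end{proof}

\section{Proof of the upper bound}
\label{sec:upper}

Let $\Delta=O(r^2\log k)$ be the degree bound in Claim~\ref{claim:game}. Let $\delta=c/(r\log^3k)$, with $c$ small enough that the volume bound in that claim is at most $k/\delta$. The tester for Theorem~\ref{thm:upper} works as follows.
\begin{enumerate}
\item Choose $s_1,\dots,s_k$ and run Merge, which may reject.
\item Run Split. This defines the game $\Gamma$.
\item Sample the walks of Claim~\ref{claim:odd} in $\Gamma$, using Theorem~\ref{thm:walks} with parameter $h$.
\item Reject if the listed edges of $\Gamma$ contain a closed walk of odd parity, and accept otherwise.
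\end{enumerate}
The tester stops and accepts if any of our bounds on sizes, degrees or queries is exceeded, or if the sampling of walks fails.

\paragraph{Completeness analysis} Suppose $G$ is bipartite. Every nonempty cell lies on one side, and Scan only outputs real edges. So Merge does not reject, and on each group the sides of the cells agree with $\phi$ or with $\phi+1$. This gives a coloring of the groups that violates no useful edge. Giving each copy the color of its group satisfies $\Gamma$, so the tester accepts.

\paragraph{Soundness analysis} Suppose $G$ is $\eps$-far from bipartite. With probability at least $0.94$, either Merge rejects or all conclusions of Claim~\ref{claim:game} hold. In the second case every coloring of $\Gamma$ violates at least $k\ge\delta\vol(\Gamma)$ edges. Claim~\ref{claim:odd} then applies, with
\[ t=O(r^2\log^7k)\qquad\text{and}\qquad N=\sqrt M\,(r\log k)^{O(1)}\ \text{ walks in all.} \]
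If the constant $C$ in Theorem~\ref{thm:upper} is large, its hypothesis guarantees that $r\le k^{1/3}$, $h\le\log M$ and $t,\Delta,N\le M$. So Theorem~\ref{thm:walks} applies as well. The tester rejects with probability at least $0.94-0.1-o(1)>2/3$.

\paragraph{Query and round analysis} By Claim~\ref{claim:cells} and (\ref{eq:tail}), steps 1 and 2 make $O(k^2r^{-2}\log^2k)$ queries with probability $1-o(1)$. They take $O(\log k)$ rounds.

Step 3 lists $k^{1-1/(2h+2)}(r\log k)^{O(1)}$ nodes, at $O(kr^2\log k)$ queries each. The exponent hidden in $O(1)$ does not depend on $h$. So for large $C$, the hypothesis $(r\log(1/\eps))^{C(h+1)}\le1/\eps$ makes this at most $k^2/r^2$ queries. The listings come in
\[ O\bigl((h+1)\,t^{(1+2^{-h})/2}\log^2M\bigr)=O\bigl(r^{1+2^{-h}}\log^{10}k\bigr) \]
rounds, and each of these takes $O(\log k)$ rounds of queries to $G$. This proves Theorem~\ref{thm:upper}.

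\section{Proof of the lower bound}
\label{sec:lower}

We first limit how fast an algorithm can trace the cycles of a hidden permutation $\pi$ of $\{1,\dots,M\}$. A query $(u,v)$ asks whether $\pi(u)=v$. If the answer is yes, the algorithm has {\em found the arc} $uv$. The arcs found form disjoint paths and cycles, and $\abs K$ denotes the number of arcs in such a component $K$.

\begin{claim}
\label{claim:perm}
There are constants $c,C>0$ such that the following holds for all $r\ge1$ and all large $M$. If an $r$-round algorithm makes at most $cM^2$ queries to a uniformly random $\pi$, then with probability at least $0.98$ every component $K$ that it finds has $\abs K\le Cr\log M$.
\end{claim}

\begin{proof}
We may assume that the algorithm is deterministic. View the queries as entries of the permutation matrix. In the round in which the algorithm's own queries in some row or column reach a total of $M/10$, we let it query that whole line. If $F_j$ is the enlarged batch of round $j$, then $\sum_j\abs{F_j}\le21cM^2$.

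Call a row or column {\em open} if its arc has not been found. At the start of a round, $\pi$ restricts to a uniformly random bijection from the open rows to the open columns that avoids the known zeros. In this submatrix every line has fewer than $M/10$ known zeros.

Suppose at most $M/5$ arcs are fixed, and let $u$ and $v$ be an open row and an open column. Any admissible bijection that contains $uv$ has at least $M/2$ other arcs $u'v'$ for which $uv'$ and $u'v$ are not known zeros. Switching to these two arcs gives an admissible bijection, from which the original one can be recovered. So $uv$ is present with probability at most $2/M$. Applying this repeatedly, we obtain:
\begin{quote}
If at most $M/10$ arcs have been found, then any $p\le M/10$ given new arcs are all present with probability at most $(2/M)^p$.
\end{quote}

Let $\gamma=1/200$ and $\lambda=c'/r$ for a small constant $c'$. We follow the potential
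\[ \Phi=\sum_K(e^{\lambda\abs K}-1). \]
We end the experiment after any round that leaves $\Phi>\gamma\lambda M$ or finds more than $M/10$ arcs. Until then at most $\Phi/\lambda\le\gamma M$ arcs are known at the start of each round. So round $j$ finds at most $2\abs{F_j}/M$ arcs in expectation, and the second event has total probability at most $420c$.

Consider round $j$. Index vectors and matrices by the paths known at its start, including paths with no arcs. Let $f(K)=e^{\lambda\abs K}-1$, so that $\sum_Kf(K)\le\Phi\le\gamma M$, and let $D$ be the diagonal matrix with entries $1+f(K)$. Let $B(K,K')=3/M$ if $F_j$ contains the query from the end of $K$ to the start of $K'$, and $B(K,K')=0$ otherwise. The squared Frobenius norm of $D^{1/2}BD^{1/2}$ is at most
\[ \frac9{M^2}\bigl(\abs{F_j}+2M\Phi+\Phi^2\bigr)\le\frac14 \]
when $c$ is small, so its operator norm is at most $1/2$. The rows of $BD^{1/2}$ and the columns of $D^{1/2}B$ have squared length at most $18/M$. Hence every entry of
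\[ S=B+BDB+BDBDB+\cdots \]
is at most $3/M+2\cdot18/M=39/M$.

After the round, each component that has changed is a sequence of {\em pieces}, which are old paths and new arcs. We cut a cycle between any two of its pieces. Give an old path $K$ the value $f(K)$ and a new arc the value $\theta=e^\lambda-1$. A component whose pieces have values $x_1,\dots,x_p$ contributes
\[ \prod_i(1+x_i)-1=\sum_ix_i+\sum_{i<i'}x_ix_{i'}\prod_{i<l<i'}(1+x_l) \]
to the new potential. The old paths in the first sum account for the old potential.

To bound the rest, we sum over all possible chains of pieces. Each new arc in a chain costs a factor $2/M$ in probability and contributes at most $1+\theta\le3/2$ to the product, which is the factor $3/M$ in $B$. We distinguish whether each end of the chain is a path or an arc. Counting the increase of $\Phi$ only when the round finds at most $M/10$ arcs, its expectation is at most
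\[ \frac{2\theta\abs{F_j}}M+f^{\mathsf T}Sf+\theta f^{\mathsf T}S\one+\theta\one^{\mathsf T}Sf+\theta^2\one^{\mathsf T}BDS\one. \]
Use $S\le39/M$ and $\one^{\mathsf T}BD\one\le3(\abs{F_j}/M+\Phi)$. The expression is then
\[ O\bigl(\lambda\abs{F_j}/M+\lambda\Phi+\Phi^2/M\bigr)=O\bigl(\lambda\abs{F_j}/M+\lambda^2M\bigr). \]

Over all $r$ rounds these bounds add up to $O((c+c')\lambda M)$, which is below $\gamma\lambda M/100$ for small $c$ and $c'$. By Markov's inequality, with probability at least $0.99-420c\ge0.98$ the experiment is never ended early and finishes with $\Phi\le\gamma\lambda M\le M$. Every component then has $\abs K\le\ln(M+1)/\lambda$.
\end{proof}

\paragraph{The two distributions} With $C$ as in Claim~\ref{claim:perm}, let $\ell=\ceil{Cr\log(1/\eps)}$ and $M=\floor{10^{-6}/\eps\ell}$. Let $m$ be the largest even integer that is at most $M/500\ell$. Since $r\le\eps^{-1/3}$, we have $m\to\infty$ as $\eps\to0$, and $m\ge M/1000\ell$.

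We build an XOR game on $\{1,\dots,M\}$. Its edges are the arcs of a random permutation $\pi$ and the {\em chords} $\{1,2\},\{3,4\},\dots,\{m-1,m\}$. Choose a random coloring $\xi\in\F_2^M$ and give every edge $uv$ the sign $\xi_u+\xi_v$. This is the {\em yes} distribution. In the {\em no} distribution, the signs of the chords are replaced by independent random bits.

We turn the game into a graph by the doubling construction of~\cite{BL}. The graph $G_0$ has vertices $(v,a)$ for $a\in\F_2$. It joins $(v,0)$ to $(v,1)$ for every $v$. For every edge $uv$ of sign $s$ and every $a$, it joins $(u,a)$ to $(v,a+s+1)$. The input $G$ is a blowup of $G_0$, in which every vertex is replaced by an independent set of any fixed size $b$. In the yes case, coloring $(v,a)$ by $\xi_v+a$ shows that $G$ is bipartite.

\begin{claim}
\label{claim:far}
In the no case, $G$ is $\eps$-far from bipartite with probability $1-o(1)$.
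\end{claim}

\begin{proof}
Adding $\xi$ to all colorings, we may assume that all arcs are even. For $u\le m$, let $\pi'(u)$ be the next element of $\{1,\dots,m\}$ on the cycle of $\pi$ through $u$. Then $\pi'$ is a uniformly random permutation, so with probability $1-o(1)$ it has at most $m/100$ cycles.

Suppose some coloring violates at most $m/100$ edges of the game. Its restriction to $\{1,\dots,m\}$ violates at most $m/100$ of the $3m/2$ chords and even arcs of $\pi'$. The violated set, together with one bit for each cycle of $\pi'$, determines this restriction and hence the signs of all chords. The probability that such a coloring exists is therefore at most
\[ (150e)^{m/100}\cdot2^{m/100}\cdot2^{-m/2}=o(1). \]

Assume there is no such coloring, and take any coloring of $G_0$. Color each node $v$ of the game like $(v,0)$. If an edge $uv$ of sign $s$ is violated, then $(v,0)(v,1)$ or $(u,0)(v,s+1)$ is monochromatic. Each monochromatic edge of $G_0$ arises in this way at most three times, so there are more than $m/300$ of them. Averaging over the choice of one vertex from each independent set, every coloring of $G$ has more than $b^2m/300$ monochromatic edges. This is more than an $m/600M^2\ge\eps$ fraction of all pairs.
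\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:lower}]
Consider an $r$-round tester with at most $cM^2/2$ queries, and fix its coins. Tell it the signs of all chords, and tell it the sign of an arc whenever it finds one. A query to $G$ can then be answered by two queries to $\pi$. In the yes case the signs can be generated from $\xi$, which is independent of $\pi$. So by Claim~\ref{claim:perm}, with probability at least $0.98$ every component found has at most $\ell$ arcs.

Call a cycle of the game {\em short} if it alternates between $j\ge1$ chords and $j$ runs of arcs, each run having at most $\ell$ arcs. There are at most $m^j$ choices for the sequence of oriented chords, and at most $(2\ell)^j$ choices for the directions and lengths of the runs. Suppose the runs have $p$ arcs in all, so $p\le m\ell/2\le M/2$. The expected number of ways to fill in their $p-j$ interior nodes is at most
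\[ \frac{M(M-1)\cdots(M-p+j+1)}{M(M-1)\cdots(M-p+1)}\le\Bigl(\frac2M\Bigr)^j. \]
So a short cycle exists with probability at most $\sum_{j\ge1}(4m\ell/M)^j<0.01$.

Thus in the yes case, with probability at least $0.97$, every chord is a bridge in the multigraph formed by the chords and the arcs found. Fix $\pi$ and a transcript with this property. Flipping $\xi$ on one side of a chord changes the sign of that chord and no other sign in the transcript. So the transcript has the same probability in the yes case as in the no case.

The two distributions of transcripts are therefore within total variation distance $0.03$. By Claim~\ref{claim:far}, a correct tester would distinguish them with advantage at least $1/3-o(1)$. Hence $Q(\eps,r)>cM^2/2=\Omega\bigl(1/(\eps r\log(1/\eps))^2\bigr)$.
\end{proof}

\end{document}
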